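\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathsf C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Islands of stability and weakly turbulent instability for the Einstein-scalar field equations in three-dimensional Anti-de Sitter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the circularly symmetric Einstein equations in $2+1$ dimensions, with a negative cosmological constant and a massless complex scalar field, near Anti-de Sitter. We prove that every normal mode, however excited, is orbitally stable in the energy norm for times much longer than the turbulent time scale. The proof rests on a convexity property of the Fourier coefficients of the resonant system, which we obtain from a telescoping identity and recurrence formulae. We also prove that Anti-de Sitter itself is non-linearly unstable in every higher Sobolev norm, as predicted numerically by Bizo\'n-Ja{\l}mu\.zna: arbitrarily small real data evolve into arbitrarily large ones.
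\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long time behaviour of small perturbations of the three-dimensional Anti-de Sitter spacetime (AdS$_3$) under reflecting boundary conditions. Numerical work suggests that two opposite behaviours coexist near AdS: many perturbations cascade to high frequencies, while those dominated by one normal mode do not. We prove a theorem of each kind. We begin with the background.

\subsection{The instability of AdS}
Dafermos-Holzegel \cite{DH} conjectured that AdS is unstable. Bizo\'n-Rostworowski \cite{BR} observed numerically, in $3+1$ dimensions, that scalar perturbations of size $\epsilon$ form black holes after a time of order $\epsilon^{-2}$. Moschidis proved black hole formation for null dust and for massless Vlasov matter \cite{M1,M2}, and has announced it for the scalar field. More recently, Kehle-Moschidis \cite{KM} established weakly turbulent dynamics on Schwarzschild-AdS backgrounds.

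In $2+1$ dimensions black holes have a minimal mass, so small data cannot collapse. Bizo\'n-Ja{\l}mu\.zna \cite{BJ} nevertheless found a cascade in their simulations. They conjectured that AdS$_3$ is unstable through the growth of higher Sobolev norms of globally smooth solutions. Weak cosmic censorship for this system was recently proved by Cicortas \cite{Ci}. To our knowledge, the instability has remained open.

\subsection{Islands of stability}
Dias-Horowitz-Marolf-Santos \cite{DHMS} argued that solutions close to a single normal mode escape the cascade. Numerical evidence for such \emph{islands of stability} was given by Maliborski-Rostworowski \cite{MR} for real fields, and by Buchel-Liebling-Lehner \cite{BLL} for the first few modes of a complex field. Green-Maillard-Lehner-Liebling \cite{GMLL} related the islands to equilibria of the resonant system, whose conservation laws were found in \cite{BGLL,CEV}. For the lowest mode of a complex field, mass and charge already control the energy in the other modes. For excited modes they do not, and we know of no earlier proof of their non-linear stability for the Einstein equations.

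\subsection{Recurrence relations for the Fourier coefficients}
Chatzikaleas-Smulevici \cite{CS} proved the stability of the lowest mode for a cubic Klein-Gordon equation on a fixed AdS background. Following Bambusi-Nekhoroshev \cite{BN}, they showed that this mode is a non-degenerate extremum of the averaged Hamiltonian. This amounts to infinitely many inequalities between integrals of Jacobi polynomials. Their idea for proving these is to write the integrals as hypergeometric sums, to find recurrences by telescoping \cite{PWZ}, and to deduce monotonicity in the mode number. In their setting the excited modes are saddle points. Fourier coefficients of the Einstein-Klein-Gordon system are studied in \cite{CS2}.

We apply their idea to the Einstein equations in $2+1$ dimensions. Here it is the \emph{increments} of the Fourier coefficients that are monotone. Once the charge is used as a second constraint, this makes every mode a global extremum.

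\section{Main results}

\subsection{The Einstein-scalar field system}
We consider
\[
\operatorname{Ric}(g)+2g=\re(d\phi\otimes d\bar\phi),\qquad \Box_g\phi=0,
\]
for a complex field $\phi(t,\theta)$ and a metric
\[
g=\frac{-Ae^{-2\delta}dt^2+A^{-1}d\theta^2}{4\nu}+\tan^2(\theta/2)\,d\vartheta^2,\qquad \nu=\cos^2(\theta/2).
\]
The centre is $\theta=0$. Conformal infinity is $\theta=\pi$, where we impose $\phi=0$ and $\delta=0$. Primes denote $\partial_\theta$. Set
\[
N=Ae^{-\delta},\qquad (X,Y)=\sqrt{2\tan(\theta/2)}\,\big(\phi',N^{-1}\partial_t\phi\big),\qquad \varrho=|X|^2+|Y|^2 .
\]
The field equations reduce to the following system (see \cite{BJ}, whose radial and time coordinates are half of ours):
\begin{gather*}
\partial_tX=(NY)'-\frac{NY}{2\sin\theta},\qquad \partial_tY=(NX)'+\frac{NX}{2\sin\theta},\\
\delta'=-\nu\varrho,\qquad A=1-\nu m,\qquad m'=A\varrho,\qquad m|_{\theta=0}=0 .
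\end{gather*}
With $\mm=me^{-\delta}$, the constraints integrate to
\begin{equation}\label{N}
\delta=\int_\theta^\pi\nu\varrho,\qquad \mm=\int_0^\theta\varrho e^{-\delta},\qquad N=e^{-\delta}-\nu\mm=1-\frac12\int_\theta^\pi\mm\sin .
\end{equation}

We combine $X$ and $Y$ into one function on $\mathbb T=\mathbb R/2\pi\mathbb Z$ by setting $u(\pm\theta)=(X\pm Y)(\theta)/\sqrt2$. We extend $N=N[u]$, $\mm$ and $\varrho$ evenly, and write $\sigma u(\theta)=u(-\theta)$. The system becomes
\begin{equation}\label{eq}
\partial_tu=J(N[u]u),\qquad J=\partial_\theta+\frac{1}{2\sin\theta}\,\sigma .
\end{equation}
AdS$_3$ is the solution $u=0$, and real $u$ correspond to real $\phi$.

\subsection{Weighted Sobolev spaces}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb T)$, the latter antilinear in its first argument. In Section \ref{S3} we find an orthonormal basis $\{e_j: j\in\mathbb Z\setminus\{0\}\}$ with $Je_j=-ije_j$. These are the normal modes. For $u=\sum u_je_j$ and $s\in\mathbb Z$, let $\|u\|_s=\|J^su\|$ be the norm of $H^s$. Thus $\|u\|$ is the energy norm, and $\|u\|_s$ controls $s+1$ derivatives of $\phi$. We call $u$ \emph{smooth} if it lies in every $H^s$.

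Smooth data with $\|u(0)\|\le1/4$ have a unique global smooth solution (Proposition \ref{gwp}). It conserves the mass $M=\mm(\pi)$ and the charge $\mathcal N(u)=\sum|u_j|^2/j$.

\subsection{Statement of the main results}

\begin{theorem}[Main result 1: Every mode lies in an island of stability]\label{T1}
For each integer $\gamma\ge1$ there are constants $c,C,\epsilon_0,\eta_0>0$ with the following property. Let $0<\epsilon\le\epsilon_0$ and $\epsilon^{1/2}\le\eta\le\eta_0$, and let $u(0)$ be smooth with
\[
\|u(0)-\epsilon e_\gamma\|\le\epsilon\eta,\qquad \|u(0)\|_1\le\epsilon^{9/10}.
\]
Then the solution of \eqref{eq} satisfies
\[
\inf_{\vartheta\in\mathbb R}\|u(t)-\epsilon e^{i\vartheta}e_\gamma\|\le C\epsilon\eta\qquad\text{for }\ |t|\le\frac{c\log(1/\epsilon)}{\epsilon^2\eta}.
\]
\end{theorem}

\begin{theorem}[Main result 2: Instability of AdS$_3$]\label{T2}
Fix an integer $s\ge1$ and $\mu,T>0$. For every sufficiently small $\epsilon>0$ there is a real, global, smooth solution of \eqref{eq} with $\|u(0)\|\le2\epsilon$ and $\|u(0)\|_s\le\mu$ such that
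\[
\|u(t)\|_s\ge\frac\mu4\exp\Big(\frac{2s+1}{20}\,\epsilon^2t\Big)\qquad\text{for }\ 0\le t\le T\epsilon^{-2}.
\]
In particular, there are arbitrarily small data in $H^s$ whose evolution becomes arbitrarily large in $H^s$.
\end{theorem}

\subsection{Remarks}
In Theorem \ref{T1} the relative size $\eta$ of the island may be kept fixed as $\epsilon\to0$, while the time of stability, measured in units of $\epsilon^{-2}$, diverges. For $\eta=\epsilon^{1/2}$ this time exceeds $\epsilon^{-5/2}$. The Lyapunov functional of Section \ref{S5} is exactly conserved by the resonant system, so in that system the modes are stable for all times. For the Einstein equations we do not prove stability for all times, and we do not treat the modes of a real field.

Theorem \ref{T2} proves the instability predicted in \cite{BJ} in the sense of Lyapunov. The growth is exponential on the time scale $\epsilon^{-2}$, and for $s=1$ this rate is optimal up to a constant, by \eqref{H1}. As in the result of \cite{CKSTT} for the Schr\"odinger equation, the growth factor is arbitrary but finite. Whether a single small solution can have unbounded norms remains open.

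\subsection{Strategy of the proofs}
For Theorem \ref{T1}, we show that the Fourier coefficients $\C_{\gamma k}$ lie above an affine function of $1/k$, with equality only at $k=\gamma$ (Proposition \ref{unif}). This yields a coercive combination of the averaged Hamiltonian, the energy and the charge. We then show that this combination is almost conserved.

For Theorem \ref{T2}, a narrow pulse of energy $\epsilon^2$ blue-shifts a much weaker pulse that travels next to it. This exchange of energy between nearby beams is the mechanism of \cite{DFLY,M1}. The new difficulty is that waves in $2+1$ dimensions have tails, and the pulses must cross the centre about $\epsilon^{-2}$ times. We handle it with the recurrence relation for the eigenfunctions, written as a shift operator. This proof does not use Proposition \ref{unif}.

\subsection{Organization of the paper}
Section \ref{S3} treats the linear problem and Section \ref{S4} the Fourier coefficients. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S5} and \ref{S6}. Appendix \ref{App} contains the standard estimates that give global regularity.

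\section{The linear eigenvalue problem}\label{S3}

\subsection{The eigenfunctions}
Let $z=\cos\theta$ and let $P_l(z)$ be the Legendre polynomials. They satisfy
\begin{equation}\label{leg}
(1-z^2)\partial_zP_j=j(P_{j-1}-zP_j),\qquad (1-z^2)\partial_zP_{j-1}=j(zP_{j-1}-P_j).
\end{equation}
For $j\ge1$, let $e_j$ be the function with components
\[
X_j=\tfrac12\sqrt{j\cot(\theta/2)}\,(P_j-P_{j-1}),\qquad Y_j=-\tfrac i2\sqrt{j\tan(\theta/2)}\,(P_j+P_{j-1}),
\]
and set $e_{-j}=\bar e_j=\sigma e_j$. By \eqref{leg}, $Je_j=-ije_j$. By \eqref{leg} and the Christoffel-Darboux formula,
\begin{equation}\label{dens}
|X_j|^2+|Y_j|^2=p_j(z)\sin\theta,\qquad p_j=\frac1j\sum_{l=0}^{j-1}\big(l+\tfrac12\big)P_l^2 .
\end{equation}
In particular $\|e_j\|=1$. The functions $X_j$ and $Y_j$ are the Jacobi polynomials $P_{j-1}^{(1,0)}$ and $P_{j-1}^{(0,1)}$ multiplied by the square roots of their weights. Hence the $e_j$ form an orthonormal basis.

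We realise $J$ as the skew-adjoint operator with this eigenbasis. The solutions of $Ju=0$ are spanned by $X=\cot^{1/2}(\theta/2)$ and $Y=\tan^{1/2}(\theta/2)$, and none is in $L^2$. So the domain $H^1$ consists of all $u\in L^2$ with $Ju\in L^2$ away from $\theta=0,\pi$.

We have $\sigma J=-J\sigma$ and, for Lipschitz $f$,
\begin{equation}\label{comm}
[J,f]=f'+\frac{f(-\theta)-f(\theta)}{2\sin\theta}\,\sigma .
\end{equation}
For even $f$ this gives $2\re\langle y,J(fy)\rangle=\int f'|y|^2$. Finally, $(|X|^2)'$ and $-(|Y|^2)'$ are bounded above by $2\varrho^{1/2}$ times the modulus of the components of $Ju$. Integrating from $0$ and from $\pi$ respectively, we obtain
\begin{equation}\label{sup}
\|u\|_{L^\infty}^2\le C\|u\|\,\|u\|_1 .
\end{equation}

\subsection{The shift operator}

\begin{lemma}[Recurrence relation for the eigenfunctions]\label{shift}
Let $K=i(2J-i)^{-1}$ and $S=e^{i\theta}+K\sigma$. Then $[J,S]=iS$ and, for every even $n\in C^1(\mathbb T)$,
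\[
SJn-nJS=e^{i\theta}(n'-in)-\tfrac i2(K\sigma n+nK\sigma).
\]
Moreover, $\|K\sigma y\|$ and $\|(K\sigma)^*y\|$ are at most $\|y\|_{-1}$.
\end{lemma}

\begin{proof}
By \eqref{comm}, $[J,e^{i\theta}]=ie^{i\theta}-i\sigma$. Since $2JK=i(1+K)$, we have $[J,K\sigma]=i\sigma+iK\sigma$. The sum of the two is $iS$. In the same way,
\[
e^{i\theta}Jn-nJe^{i\theta}=e^{i\theta}(n'-in)+in\sigma,\qquad
K\sigma Jn-nJK\sigma=-in\sigma-\tfrac i2(K\sigma n+nK\sigma),
\]
and we add these. The bounds follow from $Ke_j=-e_j/(2j+1)$.
\end{proof}

\section{The Fourier coefficients}\label{S4}

\subsection{Definition of the Fourier coefficients}
For $0\le\theta\le\pi$, let
\[
m[u](z)=\int_{-\theta}^{\theta}|u|^2,\qquad \mathcal H(u)=\int_{-1}^1m[u]^2\,dz,\qquad n_2[u](\pm\theta)=-\frac12\int_{-1}^{z}m[u]\,dz .
\]
By \eqref{N}, and by differentiating $\mathcal H$ with respect to the real inner product $\re\langle\cdot,\cdot\rangle$,
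\begin{equation}\label{exp}
\|N[u]-1-n_2[u]\|_{C^1}\le C\|u\|^4,\qquad \nabla\mathcal H(u)=-8\,n_2[u]\,u .
\end{equation}
So $\mathcal H$ is, up to a constant factor, the quartic part of the Hamiltonian. With $m_j=m[e_j]=m_{-j}$, the Fourier coefficients that we need are
\[
\C_{jk}=\int_{-1}^1m_jm_k\,dz .
\]
The goal of this section is the following.

\begin{prop}[Uniform estimates for $\C_{\gamma k}$]\label{unif}
For each $\gamma\ge1$ there are $\alpha\in\mathbb R$ and $\beta,c_\perp>0$ such that
\[
\C_{\gamma\gamma}=\alpha+\frac\beta\gamma,\qquad\qquad \C_{\gamma k}\ge\alpha+\frac\beta k+c_\perp\quad\text{for all }k\in\mathbb Z\setminus\{0,\gamma\}.
\]
\end{prop}

\subsection{Recurrence relations}
For integers $r\ge0$ and $k\ge1$, define
\[
a_r=4^{-r}\binom{2r}{r},\qquad \omega_r=\frac{(4r+3)a_r^4}{(r+1)^4},\qquad \psi_k(r)=\prod_{i=0}^r\frac{k^2-i^2}{k^2-(i+\frac12)^2}.
\]
Note that $\psi_k(r)=0$ for $k\le r$.

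\begin{lemma}[Hypergeometric formula for $\C_{jk}$]\label{formula}
For all $j,k\ge1$,
\[
\C_{jk}=\frac12+\frac1{32}\sum_{r\ge0}\omega_r\,\psi_j(r)\psi_k(r).
\]
\end{lemma}

\begin{proof}
Adams' linearization formula \cite[Section 6.8]{AAR} states that $(l+\frac12)\int_{-1}^1P_l^2P_{2r}\,dz$ vanishes for $l<r$ and equals $a_r^2F(l,r)$ for $l\ge r$, where
\[
F(l,r)=\big(l+\tfrac12\big)\frac{\Gamma(l-r+\frac12)\Gamma(l+r+1)}{\Gamma(l-r+1)\Gamma(l+r+\frac32)}.
\]
This summand telescopes:
\[
F(l,r)=G(l+1,r)-G(l,r),\qquad G(l,r)=\frac{\Gamma(l-r+\frac12)\Gamma(l+r+1)}{\Gamma(l-r)\Gamma(l+r+\frac12)},\qquad G(r,r)=0 .
\]
Indeed, after cancelling Gamma functions this identity reads
\[
(l-r+\tfrac12)(l+r+1)-(l-r)(l+r+\tfrac12)=l+\tfrac12 .
\]
By \eqref{dens}, the number $b_j(r)=\int_{-1}^1p_jP_{2r}\,dz$ therefore equals $a_r^2G(j,r)/j$ for $r<j$, and vanishes otherwise. Hence $b_j(0)=1$ and
\[
(r+1)^2\big(j^2-(r+\tfrac12)^2\big)\,b_j(r+1)=(r+\tfrac12)^2\big(j^2-(r+1)^2\big)\,b_j(r).
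\]
Solving this recurrence gives
\[
b_j(r)-b_j(r+1)=\frac{(4r+3)\,a_r^2}{4(r+1)^2}\,\psi_j(r).
\]
Now $m_j=\int_z^1p_j$, so $m_j-\frac12$ is odd in $z$. Since $(4r+3)P_{2r+1}=\partial_z(P_{2r+2}-P_{2r})$, integration by parts gives
\[
\int_{-1}^1\big(m_j-\tfrac12\big)P_{2r+1}\,dz=-\frac{b_j(r)-b_j(r+1)}{4r+3}.
\]
Parseval's identity, with $\int P_{2r+1}^2=2/(4r+3)$, completes the proof.
\end{proof}

\begin{lemma}[Properties of the summand]\label{summand}
On the range $k\ge r+1$, the sequence $\psi_k(r)$ is decreasing and larger than $1$, and $k\psi_k(r)$ is convex. For $l\ge1$,
\[
\psi_l(l-1)=\frac1{2a_{2l}},\qquad \psi_{l+1}(l-1)=\frac{l+1}{2l+\frac12}\,\psi_l(l-1).
\]
Moreover, $\frac1{\pi(r+1/2)}\le a_r^2\le\frac1{\pi(r+1/4)}$.
\end{lemma}

\begin{proof}
Each factor of $\psi_k(r)$ equals $1+(i+\frac14)/(k^2-(i+\frac12)^2)$. So for $k>r+\frac12$, $\psi_k(r)$ is a convergent power series in $k^{-2}$ with positive coefficients and constant term $1$. This proves the first claim. The two identities follow from
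\[
\psi_k(r)=\frac{k\,\Gamma(k+r+1)\Gamma(k-r-\frac12)}{\Gamma(k-r)\Gamma(k+r+\frac32)}.
\]
Finally, the recurrence $a_{r+1}=a_r(2r+1)/(2r+2)$ shows that $(r+\frac14)a_r^2$ increases and $(r+\frac12)a_r^2$ decreases. Both tend to $1/\pi$ by Wallis' formula.
\end{proof}

\subsection{Monotonicity}

\begin{lemma}[Monotonicity of the increments]\label{convex}
For every $j\ge1$, the sequence $(k+1)\C_{j,k+1}-k\C_{jk}$, $k\ge1$, is strictly increasing.
\end{lemma}

\begin{proof}
Fix $l\ge2$ and set
\[
D(r)=(l+1)\psi_{l+1}(r)-2l\psi_l(r)+(l-1)\psi_{l-1}(r).
\]
By Lemma \ref{formula}, we must show that $\sum_r\omega_r\psi_j(r)D(r)>0$. We have $D(r)\ge0$ for $r\le l-2$ by Lemma \ref{summand}, and for $r\ge l$ because then $\psi_l(r)=\psi_{l-1}(r)=0$. So only the term $r=l-1$ can be negative. We show that the term $r=0$ outweighs it.

Since $k\psi_k(0)=k+\frac18\big(\frac1{k-1/2}+\frac1{k+1/2}\big)$, and $\omega_0=3$, $\psi_j(0)>1$,
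\[
\omega_0\psi_j(0)D(0)=\frac{3\,\psi_j(0)\,l}{2(l^2-\frac14)(l^2-\frac94)}>\frac3{2l(l^2-\frac94)} .
\]
By Lemma \ref{summand}, $D(l-1)\ge-\frac{3l-1}2\psi_l(l-1)$, and $0\le\psi_j(l-1)\le\psi_l(l-1)$ for every $j$. Therefore
\[
-\omega_{l-1}\psi_j(l-1)D(l-1)\le\frac{3l-1}2\cdot\frac{4l-1}{\pi^2l^4(l-\frac34)^2}\cdot\frac{\pi(4l+1)}8<\frac1{l(l-\frac34)^2}.
\]
It remains to check that $2(l^2-\frac94)\le3(l-\frac34)^2$. The difference of the two sides is $(l-\frac94)^2+\frac98$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unif}]
By Lemma \ref{convex}, the sequence $k\C_{\gamma k}$, $k\ge1$, is strictly convex. So there are $\alpha,\beta$ and $c>0$ with $\gamma\C_{\gamma\gamma}=\alpha\gamma+\beta$ and
\[
k\C_{\gamma k}-\alpha k-\beta\ge c|k-\gamma|\qquad(k\ge1).
\]
Dividing by $k$ proves the estimate for positive $k\ne\gamma$, since $|k-\gamma|/k\ge1/(\gamma+1)$. Lemmata \ref{formula} and \ref{summand} give $\C_{\gamma,\gamma+1}\le\C_{\gamma\gamma}$. Hence $\alpha+\beta/(\gamma+1)<\alpha+\beta/\gamma$, that is, $\beta>0$. For negative $k$ we have $\C_{\gamma k}=\C_{\gamma|k|}$, so the difference $\C_{\gamma k}-\alpha-\beta/k$ exceeds its value at $|k|$ by $2\beta/|k|$. This covers all $k<0$, including $k=-\gamma$.
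\end{proof}

\section{Stability of the normal modes}\label{S5}

Fix $\gamma\ge1$. Constants in this section may depend on $\gamma$. We define
\[
\mathcal Q(v)=\frac1{2\pi}\int_0^{2\pi}\mathcal H(e^{tJ}v)\,dt,\qquad
\mathcal F(v)=\mathcal Q(v)-2\alpha\|v\|^2-2\beta\mathcal N(v)+\C_{\gamma\gamma},
\]
and $d(v)=\inf_\vartheta\|v-e^{i\vartheta}e_\gamma\|$. All three are invariant under $e^{tJ}$.

\begin{lemma}[Coercivity]\label{coer}
If $\|v\|\le2$, then $C^{-1}d(v)^2\le\mathcal F(v)\le Cd(v)^2$.
\end{lemma}

\begin{proof}
The time average of $m[e^{tJ}v]$ is $\bar m=\sum|v_j|^2m_j$. By Jensen's inequality, with norms in $L^2(dz)$,
\[
\mathcal Q(v)\ge\|\bar m\|^2=\|\bar m-m_\gamma\|^2+2\sum_j\C_{\gamma j}|v_j|^2-\C_{\gamma\gamma}.
\]
Let $w=\sum_{j\ne\gamma}|v_j|^2$. Proposition \ref{unif} gives, for every $v\in L^2$,
\[
\mathcal F(v)\ge\|\bar m-m_\gamma\|^2+2c_\perp w .
\]
Since $0\le m_j\le1$, we have $\big||v_\gamma|^2-1\big|\,\|m_\gamma\|\le\|\bar m-m_\gamma\|+\sqrt2\,w$. The lower bound follows, because $d(v)^2=(|v_\gamma|-1)^2+w$. For the upper bound, $\mathcal F$ is a non-negative continuous polynomial on $L^2$ that vanishes at $e^{i\vartheta}e_\gamma$. So its differential vanishes there too.
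\end{proof}

\begin{lemma}[Time-averaging]\label{avg}
Let $u$ be a smooth solution with $\|u\|\le2\epsilon\le1/2$ and $\|u\|_1\le\epsilon\Lambda$ on $[0,t]$, where $\Lambda\ge1$. Then
\[
|\mathcal Q(u(t)/\epsilon)-\mathcal Q(u(0)/\epsilon)|\le C(\epsilon^2\Lambda+\epsilon^4\Lambda^2t).
\]
\end{lemma}

\begin{proof}
Let $v=e^{-tJ}u/\epsilon$ and $B(t,v)=e^{-tJ}\big(n_2[e^{tJ}v]\,e^{tJ}v\big)$. Let $\bar B(v)$ be the average of $B$ over its period $2\pi$. By \eqref{exp} and \eqref{comm}, $\nabla\mathcal Q=-8\bar B$ and $\partial_tv=\epsilon^2JB(t,v)+O(\epsilon^4\Lambda)$ in $L^2$. Hence
\[
\frac d{dt}\mathcal Q(v)=-8\epsilon^2I(t,v)+O(\epsilon^4\Lambda),\qquad I(t,v)=\re\langle\bar B(v),JB(t,v)\rangle .
\]
For fixed $v$, the average of $I$ is $\re\langle\bar B,J\bar B\rangle=0$.

On $\{\|v\|\le2,\ \|v\|_1\le\Lambda\}$, the maps $B$ and $\bar B$ are Lipschitz in $L^2$, uniformly in $\Lambda$, and are bounded by $C\Lambda$ in $H^1$. Moving $J$ onto the factor that is not differenced, we find
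\[
|I|\le C\Lambda,\qquad |I(t,v)-I(t,\tilde v)|\le C\Lambda\|v-\tilde v\| .
\]
During one period $v$ moves by $O(\epsilon^2\Lambda)$ in $L^2$. So each complete period changes $\mathcal Q$ by $O(\epsilon^4\Lambda^2)$, and the last, incomplete period changes it by $O(\epsilon^2\Lambda)$.
\end{proof}

Near a mode the metric is almost static. This improves the general bound \eqref{H1}.

\begin{lemma}[Slow growth of the $H^1$ norm]\label{slow}
Let $\epsilon$ be small and let $u$ be a smooth solution with $d(u/\epsilon)\le\zeta\le1/2$ on $[0,t]$. Then $\|u(t)\|_1\le Ce^{C\epsilon^2\zeta t}\|u(0)\|_1$.
\end{lemma}

\begin{proof}
Let $N_*$ and $\varrho_*$ be the functions associated with $\epsilon e^{i\vartheta}e_\gamma$. They do not depend on $\vartheta$, and $\varrho_*\le C\epsilon^2$. We have
\[
\|\varrho-\varrho_*\|_{L^1}\le C\epsilon^2\zeta,\qquad \|\varrho-\varrho_*\|_{L^2}\le C\epsilon\zeta(\epsilon+\|u\|_{L^\infty}).
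\]
By \eqref{sup}, it follows that $\|(\varrho-\varrho_*)u\|\le C\epsilon^2\zeta\|u\|_1$. Put $n=N-N_*$ and $f=N_*n'-N_*'n$, which is odd. By \eqref{diff},
\[
|f/\sin\theta|\le C\epsilon^2\zeta,\qquad |f'|\le C(\epsilon^2\zeta+|\varrho-\varrho_*|).
\]
Then \eqref{comm} gives $\|J(fu)\|\le C\epsilon^2\zeta\|u\|_1$.

The function $y=J(N_*u)$ has $\|y\|\simeq\|u\|_1$ and solves $\partial_ty=J(N_*y)+J(ny)+J(fu)$. Therefore
\[
\frac d{dt}\int N_*|y|^2=\int f|y|^2+2\re\langle N_*y,J(fu)\rangle\le C\epsilon^2\zeta\int N_*|y|^2 .
\]
Gr\"onwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We treat $t\ge0$; negative times are identical. Let $C_1\ge2$ be a constant to be fixed, and let $\eta_0=1/(2C_1)$. Suppose that $d(u/\epsilon)\le C_1\eta$ on $[0,t]$, where $t\le c\log(1/\epsilon)/(\epsilon^2\eta)$.

If $c\le1$ is small in terms of $C_1$, Lemma \ref{slow} allows us to take $\Lambda=C\epsilon^{-1/5}$ in Lemma \ref{avg}. Since $\eta^3\ge\epsilon^{3/2}$, the change of $\mathcal Q(u/\epsilon)$ is at most
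\[
C\big(\epsilon^{9/5}+\epsilon^{8/5}\eta^{-1}\log(1/\epsilon)\big)\le\eta^2
\]
for small $\epsilon$. The charge is conserved, and $\|u/\epsilon\|^2$ changes by $O(\epsilon^2)$ by \eqref{mass}. Lemma \ref{coer}, applied at times $0$ and $t$, now gives $d(u(t)/\epsilon)\le C_2\eta$ with $C_2\ge1$ independent of $C_1$. We choose $C_1=2C_2$ and conclude by continuity.
\end{proof}

\section{Instability of Anti-de Sitter}\label{S6}

A \emph{ray} of $N$ is a solution of $\dot q=-N(t,q)$. For $\theta\in\mathbb T$, we write $|\theta|\in[0,\pi]$ for its distance to $0$.

\begin{lemma}[Concentration along rays]\label{ray}
Let $N$ be even and smooth, with $\|N-1\|_{C^1}\le\omega$ on $[0,t_*]$, and let $q$ be a ray. Let $y$ be a smooth solution of
\[
\partial_ty=J(Ny)+sN'y+F,
\]
and set $V(t)=\int(1-\cos(\theta-q(t)))|y|^2$. Then, with $C=C(s)$ and all suprema over $[0,t_*]$,
\[
\sup V\le Ce^{C\omega t_*}\Big(V(0)+\sup\|y\|\Big(\sup\|y\|_{-1}+\int_0^{t_*}\|F\|\,dt\Big)\Big).
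\]
\end{lemma}

\begin{proof}
Let $n=N-1$ and $Z=\langle y,Sy\rangle$. By Lemma \ref{shift}, $Z=\int e^{i\theta}|y|^2+O(\|y\|\|y\|_{-1})$ and
\begin{align}
\dot Z&=-iZ+\int e^{i\theta}\big((2s+1)n'-in\big)|y|^2+O(\mathcal E),\notag\\
\frac d{dt}\|y\|^2&=(2s+1)\int N'|y|^2+O(\|y\|\|F\|),\label{en}
\end{align}
where $\mathcal E=\|y\|(\omega\|y\|_{-1}+\|F\|)$. Set $W=\|y\|^2-\re(e^{-iq}Z)$, so that $W=V+O(\|y\|\|y\|_{-1})$. The term $-iZ$ cancels exactly against the leading part of $\dot q=-1-n(q)$, and we get
\[
\dot W=\int\Big((2s+1)n'\,\big(1-\cos(\theta-q)\big)+\big(n(q)-n(\theta)\big)\sin(\theta-q)\Big)|y|^2+O(\mathcal E).
\]
Since $x\sin x\le2(1-\cos x)$ on $[0,\pi]$, the integral is at most $C\omega V$. We conclude by Gr\"onwall's inequality.
\end{proof}

\begin{lemma}[Blue-shift next to a pulse]\label{blue}
For every $T>0$ there is a real smooth $v_0$ with $\|v_0\|=1$ and the following property. For all small $\epsilon$, the solution with data $\epsilon v_0$ has a ray $q_1$ such that
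\[
\int_0^tN'(\tau,q_1(\tau))\,d\tau\ge\frac{\epsilon^2t}{10}-C\epsilon^2\qquad\text{for }\ 0\le t\le T\epsilon^{-2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the pulse stays narrow.} Given $\kappa>0$, choose a real smooth unit vector $v_0$ with
\[
\int(1-\cos\theta)|v_0|^2+\|v_0\|_{-1}\le\kappa .
\]
This is possible because narrow normalized bumps tend weakly to zero, $J^{-1}$ is compact, and smooth elements are dense. Below, $o(1)$ refers to $\kappa+\epsilon\to0$ with $T$ fixed, and is uniform for $0\le t\le T\epsilon^{-2}$.

By \eqref{N}, $0\le\mm\le M\le\epsilon^2$, so $\|N-1\|_{C^1}\le C\epsilon^2$. The function $w=J^{-1}u$ solves $\partial_tw=NJw$. Hence $\frac d{dt}\|w\|^2=-\int N'|w|^2$, and $\|u\|_{-1}\le e^{CT}\kappa\epsilon$. Let $q_0$ be the ray starting at $0$. Lemma \ref{ray} with $s=0$ and $F=0$, together with \eqref{mass}, gives
\[
\int(1-\cos(\theta-q_0))|u|^2=o(1)\epsilon^2,\qquad \|u\|^2=(1+o(1))\epsilon^2 .
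\]
By \eqref{N}, for each fixed $\ell>0$ we therefore have
\begin{equation}\label{step}
\mm(t,\theta)=\epsilon^2\big(\mathbf 1_{|\theta|>|q_0|}+o(1)\big)\qquad\text{if }\ \big||\theta|-|q_0|\big|\ge\ell .
\end{equation}
Integrating, we get, uniformly in $\theta$,
\begin{equation}\label{peak}
N(t,\theta)=1-\epsilon^2\,\nu\big(\max(|\theta|,|q_0|)\big)+o(1)\epsilon^2 .
\end{equation}

\emph{Step 2: a neighbouring ray stays nearby.} Let $q_1$ be the ray starting at $1/20$, and let $\Delta=q_1-q_0$. Since $|N'|\le\epsilon^2/2$, we have $\Delta\ge\ell:=e^{-T/2}/20$. Since $\nu$ decreases on $[0,\pi]$, \eqref{peak} gives
\[
\dot\Delta=N(q_0)-N(q_1)\le o(1)\epsilon^2 .
\]
Hence $\ell\le\Delta\le1/10$ when $\kappa$ and $\epsilon$ are small.

\emph{Step 3: the rate.} Recall that $N'(q_1)=\frac12\mm(q_1)\sin q_1$. We claim that
\[
N'(q_1)\ge\frac{\epsilon^2}2\Big((\sin q_1)_+-\frac1{10}\Big).
\]
If $|\sin q_1|\le1/10$, this follows from $0\le\mm\le\epsilon^2$. If $\sin q_1>1/10$, then $|q_1|=|q_0|+\Delta$, and \eqref{step} gives $\mm(q_1)=(1+o(1))\epsilon^2$. If $\sin q_1<-1/10$, then $|q_1|=|q_0|-\Delta$, and $\mm(q_1)=o(1)\epsilon^2$. The claim holds in all three cases.

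Since $\dot q_1=-1+O(\epsilon^2)$, we have $\int_0^t(\sin q_1)_+\ge(1-C\epsilon^2)t/\pi-C$. The lemma follows because $1/\pi-1/10>1/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $v_0$ from Lemma \ref{blue}, and fix a small $\epsilon$ with $\epsilon\|v_0\|_s\le\mu/2$. Let $u$, $N$ and $q_1$ be as in that lemma, and let $t_*=T\epsilon^{-2}$. Choose real smooth unit vectors $y_0^\lambda$ such that, as $\lambda\to\infty$,
\[
\int(1-\cos(\theta-q_1(0)))|y_0^\lambda|^2\to0,\qquad \|y_0^\lambda\|_{-1}\to0 .
\]
Let $u^\lambda$ be the solution with data $\epsilon v_0+\frac\mu2J^{-s}y_0^\lambda$, and let $N^\lambda=N[u^\lambda]$. These data are real, have $H^s$ norm at most $\mu$, and converge to $\epsilon v_0$ in $L^2$. All limits below are uniform on $[0,t_*]$.

By Proposition \ref{gwp}, $u^\lambda$ is bounded in $H^s$ and converges to $u$ in $L^2$, hence in $H^{s-1}$. By \eqref{diff}, $N^\lambda\to N$ in $C^1$. Set $y=\frac2\mu J^s(u^\lambda-u)$. Then $\|y\|$ is bounded and $\|y\|_{-1}\to0$. By \eqref{high},
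\[
\partial_ty=J(N^\lambda y)+s(N^\lambda)'y+F,
\]
where
\[
\tfrac\mu2F=J\big((N^\lambda-N)J^su\big)+s(N^\lambda-N)'J^su+R_s(u^\lambda)-R_s(u).
\]
Since $u$ is smooth, Lemma \ref{rem} shows that $\|F\|\to0$.

The ray of $N^\lambda$ starting at $q_1(0)$ converges to $q_1$. So Lemma \ref{ray} gives $\int(1-\cos(\theta-q_1))|y|^2\to0$. As $N'$ is uniformly continuous, \eqref{en} becomes
\[
\frac d{dt}\|y\|^2=(2s+1)N'(t,q_1)\|y\|^2+o(1),
\]
and thus
\[
\|y(t)\|\to\exp\Big(\frac{2s+1}2\int_0^tN'(\tau,q_1(\tau))\,d\tau\Big).
\]
Finally, $|\langle J^su,y\rangle|\le\|u\|_{s+1}\|y\|_{-1}\to0$, so $\|u^\lambda\|_s^2\ge\frac{\mu^2}4\|y\|^2-o(1)$. By Lemma \ref{blue}, $u^\lambda$ has the stated properties for large $\lambda$.
\end{proof}

\appendix

\section{Global regularity}\label{App}

Throughout, $\|u\|,\|\tilde u\|\le1/2$. From \eqref{N} we read off, for $n=N[u]-N[\tilde u]$,
\begin{equation}\label{diff}
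|n|+\Big|\frac{n'}{\sin\theta}\Big|\le C\|\varrho-\tilde\varrho\|_{L^1},\qquad
|n''|\le C|\varrho-\tilde\varrho|+C(1+\tilde\varrho)\|\varrho-\tilde\varrho\|_{L^1}.
\end{equation}
By \eqref{comm}, $[J,N]=N'$ and $[J,N']=b$, where $b=N''-(N'/\sin\theta)\sigma$. Hence, for $s\ge1$,
\begin{equation}\label{high}
J^{s+1}(Nu)=J(NJ^su)+sN'J^su+R_s(u),\qquad R_s(u)=\sum_{l=0}^{s-1}(s-l)J^l\big(b\,J^{s-1-l}u\big).
\end{equation}

\begin{lemma}[Lower order terms]\label{rem}
We have $\|R_1(u)\|\le C\|u\|^2\|u\|_1$, and $\|R_s(u)\|\le C(\|u\|_{s-1})\|u\|_s$ for $s\ge2$. On bounded subsets of $H^s$, the map $R_s$ is uniformly continuous from $L^2$ to $L^2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{diff} with $\tilde u=0$ and \eqref{sup}.

For the rest, we view $\Psi=(X,Y)/\sqrt{\sin\theta}$ as a spinor field on $\mathbb S^2$ of angular momentum $1/2$. Then $J$ is the Dirac operator, up to a factor $i$, and $\sigma$ is the chirality \cite{CH}. So $\|u\|_s$ is equivalent to the usual Sobolev norm of $\Psi$. As functions on $\mathbb S^2$,
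\[
\nabla\delta=\nu|\Psi|^2\nabla z,\qquad \nabla\mm=-|\Psi|^2e^{-\delta}\nabla z,\qquad 2b=(z-\sigma)\mm+(1-z^2)|\Psi|^2e^{-\delta}.
\]
We use the product estimate $\||\Psi|^2\|_{W^{s-1,4}}\le C\|\Psi\|_{L^8}\|\Psi\|_{W^{s-1,8}}$, the fact that $W^{s-1,4}$ is an algebra for $s\ge2$, and the compact embedding $H^s\subset W^{s-1,8}$. They show that $b\in W^{s-1,4}$ depends continuously on $\Psi\in W^{s-1,8}$. For $s\ge2$ they also give
\[
\|b\|_{W^{s-2,4}}\le C(\|u\|_{s-1}),\qquad \|b\|_{W^{s-1,4}}\le C(\|u\|_{s-1})\|u\|_s .
\]
Now $R_s$ is a sum of products of $\nabla^ib$ and $\nabla^{i'}\Psi$ with $i+i'\le s-1$, and we estimate each factor in $L^4$. Separating $i=s-1$ from $i\le s-2$ gives the bound. We also see that $R_s$ is continuous on $W^{s-1,8}$, in which bounded subsets of $H^s$ are precompact. This gives the last claim.
\end{proof}

\begin{prop}[Global smooth solutions]\label{gwp}
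Smooth data with $\|u(0)\|\le1/4$ have a unique global smooth solution of \eqref{eq}. It conserves $M$ and $\mathcal N$, and satisfies
\begin{gather}
\|u(t)\|\le\tfrac12,\qquad \big|\|u(t)\|^2-\|u(0)\|^2\big|\le C\|u(0)\|^4,\label{mass}\\
\|u(t)\|_1\le e^{C\|u(0)\|^2|t|}\|u(0)\|_1 .\label{H1}
\end{gather}
On bounded time intervals, $\|u(t)\|_s$ is bounded in terms of $\|u(0)\|_s$. Two solutions satisfy $\|u(t)-\tilde u(t)\|\le C\|u(0)-\tilde u(0)\|$ there, with $C$ depending on the interval and on $\|\tilde u(0)\|_1$.
\end{prop}

\begin{proof}
Differentiating $M=\int_0^\pi\varrho e^{-\delta}$ gives $\nabla M=2Nu$. So $\dot M=2\re\langle Nu,J(Nu)\rangle=0$. Since $\mathcal N=\langle u,(iJ)^{-1}u\rangle$ and $\langle u,Nu\rangle$ is real, $\dot{\mathcal N}=0$ as well. The inequalities $\|u\|^2e^{-\|u\|^2}\le M\le\|u\|^2$ and continuity give \eqref{mass}.

By \eqref{high},
\[
\frac d{dt}\|u\|_s^2=(2s+1)\int N'|J^su|^2+2\re\langle J^su,R_s(u)\rangle .
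\]
With Lemma \ref{rem}, this gives \eqref{H1} and then the $H^s$ bounds by induction on $s$. The difference $w=u-\tilde u$ solves $\partial_tw=J(Nw)+J((N-\tilde N)\tilde u)$. By \eqref{diff},
\[
\frac d{dt}\|w\|^2\le C(1+\|\tilde u\|_1)\|w\|^2,
\]
which gives the last claim and uniqueness. The conservation of $M$ and the $H^s$ bounds also hold for the Galerkin truncations of \eqref{eq} to the modes $|j|\le n$. Existence follows by compactness.
\end{proof}

\end{document}
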